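# On the Power of Hyperbolic Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider descriptions of polytopes by hyperbolic programs, which generalize linear and semidefinite programs. We show that every hyperbolic lift of the cut polytope on $n$ vertices has degree $2^{\Omega(n^{2/9})}$, and that every hyperbolic lift of the travelling salesman polytope on $n$ cities has degree $2^{\Omega(n^{1/9})}$. The bounds assume no symmetry and place no limit on the number of variables or on the coefficients. To our knowledge, no superpolynomial lower bound for hyperbolic lifts of these polytopes was known. The proof adapts the method of Atserias, Dawar and Ochremiak for symmetric linear programs: a small program is local, and a local computation cannot detect a parity twist. In contrast, we show that every graph property is *recognized* by a symmetric hyperbolic program of degree $n^2$.

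## 1 Introduction

Hyperbolic programming extends linear and semidefinite programming to a larger class of convex problems for which interior-point methods are available [9, 17]. A homogeneous polynomial $h$ is hyperbolic if it has only real zeros on every line in some fixed direction. It then bounds a convex cone, its *hyperbolicity cone*. The product of $d$ variables gives the non-negative orthant, and the determinant of a symmetric $d\times d$ matrix gives the positive semidefinite cone. In general, the degree of $h$ plays the role of the number of inequalities or the order of the matrix.

A polytope with many facets may be the image of a slice of a much simpler cone. Such a description is called a *lift* [7]. Yannakakis [21] proved that symmetric linear lifts of the matching and travelling salesman polytopes have exponential size. Fiorini et al. [5] removed the symmetry assumption for the travelling salesman and cut polytopes, and Rothvoss [18] removed it for matching. Lee, Raghavendra and Steurer [11] reached semidefinite lifts, with lower bounds of $2^{\Omega(n^{2/13})}$ for the cut polytope and $2^{\Omega(n^{1/13})}$ for the travelling salesman polytope. Recent preprints give exponential semidefinite lower bounds for the matching polytope [13] and for constraint satisfaction problems [10].

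Can hyperbolic programs do better? There are three reasons why these results do not give the answer.

- Hyperbolicity cones can need exponentially large matrices when written as spectrahedra [16], and a recent preprint shows that some have no semidefinite lift at all [14].
- Hyperbolic programs can certify the non-negativity of polynomials that are not sums of squares [19], whereas the proof in [11] is a reduction to sums of squares.
- A hyperbolic polynomial of polynomial degree can have exponentially many independent coefficients, so even the conjecture $\mathrm{NP}\not\subseteq\mathrm{P/poly}$ does not predict the answer.

The closest lower bounds we know are those of Saunderson [20]. They rest on chains of faces, and bounds of that kind are limited by the dimension of the set being described.

We show that hyperbolic lifts of the cut, travelling salesman and stable set polytopes need degree $2^{n^{\Omega(1)}}$. The same holds for the cone of quadratic polynomials that are non-negative on the hypercube.

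Our starting point is the work of Atserias, Dawar and Ochremiak [1] on symmetric linear programs. Their lower bounds have three steps. First, each variable of a small symmetric program depends on only a few vertices. Secondly, feasibility can then be decided by looking at a few vertices at a time, that is, in counting logic. Thirdly, such a computation cannot detect a global parity twist of the kind introduced by Cai, Fürer and Immerman [3]. What matters to us is that this argument transfers feasibility from one input to another. It needs no algebraic certificate of membership in the cone, and so it is not tied to sums of squares.

Applied directly to hyperbolic programs, the method gives a linear lower bound on the degree, and we show that this is all it can give in the recognition model of [1]. For lifts of polytopes we therefore rebuild each step. Locality comes from averaging over half of the coordinates, with no symmetry needed. Feasibility is tested by a Chebyshev polynomial in the hyperbolic eigenvalues, whose degree depends only logarithmically on that of $h$. The twist is the parity of the set $U$ in the inequality $(\sum_{i\in U}b_i)^2\ge1$, which holds for all $b\in\{\pm1\}^n$ exactly when $|U|$ is odd.

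Several ingredients come from earlier work. These inequalities, and the functional that violates them, go back to Grigoriev [8] and are also used in [11]. Lowering the degree by a random restriction is an idea from [4, 11], and our rescaling step is analogous to that in [2]. Polynomial approximation of spectral functions also appears in [11]. The new step is to compare the odd sets with the even ones, in place of proving that a functional is non-negative on squares.

Section 2 fixes notation. Section 3 treats symmetric lifts and counting logic. Section 4, which is independent of it, proves the main lemma for arbitrary lifts. The theorems are stated and derived in Section 5.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, and logarithms are base 2. The Chebyshev polynomial $T_p$ is defined by $T_p(\cos\theta)=\cos p\theta$. For $x\ge1$ it is increasing and satisfies $T_p(x)\ge\frac12(x+\sqrt{x^2-1})^p$.

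### 2.1 Hyperbolic polynomials

Let $V$ be a finite-dimensional real vector space. A homogeneous polynomial $h$ on $V$ of degree $d\ge1$ is *hyperbolic* in direction $e$ if $h(e)>0$ and, for every $v\in V$, the polynomial $t\mapsto h(te-v)$ has only real roots. These roots $\lambda_1(v)\ge\dots\ge\lambda_d(v)$ are the *eigenvalues* of $v$ with respect to $e$. Thus
$$h(v+te)=h(e)\prod_i(t+\lambda_i(v)),\qquad h(e+tv)=h(e)\prod_i(1+t\lambda_i(v)).\tag{1}$$
The *hyperbolicity cone* is $K=\{v:\lambda_d(v)\ge0\}$, and we call $d$ its degree.

We use Gårding's theorem [6] (see also [17]): $K$ is a closed convex cone with interior $\{v:\lambda_d(v)>0\}$, and $h$ is hyperbolic in the direction of every interior point, with the same cone $K$.

Write $v\preceq w$ if $w-v\in K$. The eigenvalues of $v$ lie in $[\alpha,\beta]$ if, and only if, $\alpha e\preceq v\preceq\beta e$.

By (1) and Newton's identities, $\sum_i\lambda_i(v)^j$ is a homogeneous polynomial in $v$ of degree $j$. Hence, for a univariate polynomial $f$,
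$$\operatorname{tr}f(v):=\sum_i f(\lambda_i(v))$$
is a polynomial in $v$ of degree at most $\deg f$. In particular, $\|v\|^2:=\sum_i\lambda_i(v)^2$ is a positive semidefinite quadratic form. So $\|\cdot\|$ is a seminorm, and
$$-\|v\|e\preceq v\preceq\|v\|e.\tag{2}$$

### 2.2 Lifts and shadows

A *hyperbolic lift* of a set $C\subseteq\mathbb R^N$ consists of a hyperbolicity cone $K\subseteq V$, an affine subspace $L\subseteq V$ and an affine map $\pi$ with $C=\pi(K\cap L)$. Its degree is that of $K$, and $C$ is its *shadow*. If $C$ has a lift of degree $d$, then so do its affine images and its intersections with affine subspaces. In particular, so do the faces of a polytope $C$.

As in [1], a lift *recognizes* $A\subseteq\{0,1\}^N$ if its shadow meets $\{0,1\}^N$ exactly in $A$.

The cut polytope is $\mathrm{CUT}_n=\operatorname{conv}\{bb^{\mathrm T}:b\in\{\pm1\}^n\}$. The polytope $\mathrm{TSP}_n$ is the convex hull of the incidence vectors of the Hamilton cycles of the complete graph on $[n]$.

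### 2.3 Functions on the hypercube

Expectations are over uniform $b\in\{\pm1\}^n$, and $\chi_S(b)=\prod_{i\in S}b_i$. For $a:\{\pm1\}^n\to V$, let $\hat a(S)=\mathbb E[\chi_Sa]$. For real-valued $g$ we have $\mathbb E[ga]=\sum_S\hat g(S)\hat a(S)$. Since $\|\cdot\|^2$ is a quadratic form, Parseval's identity $\sum_S\|\hat a(S)\|^2=\mathbb E\|a\|^2$ holds.

If $\Psi$ is a polynomial of degree less than $N$ in $u_1,\dots,u_N$, then each of its monomials omits a variable, and so
$$\sum_{u\in\{0,1\}^N}(-1)^{u_1+\dots+u_N}\Psi(u)=0.\tag{3}$$
This is the familiar reason why parity has no low-degree sign representation [12].

### 2.4 Counting logic

We identify a graph $G$ on $[n]$, possibly directed, with its adjacency matrix $x^G\in\{0,1\}^{[n]^2}$. Let $\mathrm C^q$ be first-order logic with counting quantifiers and $q$ variables. The *type* of a tuple of at most $q$ vertices is the set of $\mathrm C^q$-formulas it satisfies. We write $G\equiv_qH$ if $G$ and $H$ satisfy the same sentences.

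Tuples of the same type, in the same graph or in different ones, have equally many extensions of each type (see [15]). The *counting width* of a class of $n$-vertex graphs is the least $q$ for which it is closed under $\equiv_q$.

## 3 From Symmetric Lifts to Logic

In this section we apply the method of [1] directly, and then show where it stops. Following the normal form used there, we call a lift *$k$-manageable*, for $k\ge2$, if:

1. $V=\mathbb R^\Omega$, where $\Omega$ is a disjoint union of copies of sets $[n]^j$ with $0\le j\le k$;
2. the first copy is $[n]^2$, and $\pi$ is the projection onto it;
3. $h$, $e$ and $L$ are invariant under the natural action of $\mathrm{Sym}_n$.

**Lemma 1.** *A class of $n$-vertex graphs recognized by a $k$-manageable lift of degree $d$ has counting width at most $k\max(d,2)$.*

### 3.1 Transferring a solution

*Proof of Lemma 1.* Let $q=k\max(d,2)$ and $G\equiv_qH$. Partition each copy in $\Omega$ by the types of its tuples in $G$. Let $W_G$ be the space of vectors that are constant on the parts, and define $W_H$ likewise. Matching equal types gives a linear isometry $\iota:W_G\to W_H$ for the standard inner product. It fixes every $\mathrm{Sym}_n$-invariant vector.

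Let $\Phi:V\to V$ be an equivariant polynomial map of degree at most $q/k-1$. Write its $\omega$-coordinate as a sum of terms $c(\omega,\omega_1,\dots,\omega_j)v_{\omega_1}\cdots v_{\omega_j}$, with $c$ symmetric in $\omega_1,\dots,\omega_j$. By equivariance, $c$ depends only on the copies involved and on the equality pattern of the concatenated tuple, which has length at most $q$. For $v\in W_G$, each term is therefore determined by the copies and the type of that tuple. Counting extensions gives
$$\Phi(W_G)\subseteq W_G,\qquad \Phi\iota=\iota\Phi\ \text{ on }W_G.$$

This applies to $\nabla h$. Euler's identity $d\,h(v)=\langle\nabla h(v),v\rangle$ then shows that $h\circ\iota=h$ on $W_G$, so $\iota$ preserves eigenvalues. It also applies to the orthogonal projector $P$ for which $L=\{v:Pv=v_0\}$, where $v_0$ is the point of $L$ nearest the origin. Note that $v_0$ is invariant.

Suppose $v\in K\cap L$ and $\pi(v)=x^G$. Let $w$ be the orthogonal projection of $v$ onto $W_G$. Then $\pi(w)=x^G$. Since $P$ is self-adjoint and preserves $W_G$, we also have $w\in L$.

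We claim that $w\in K$. Otherwise, take $t>-\lambda_d(w)>0$, and put $z=w+te$ and $y=\nabla h(z)/h(z)\in W_G$. The point $z$ is interior to $K$. By (1), $\langle y,v\rangle$ is the sum of the eigenvalues of $v$ with respect to $z$, so it is non-negative. But
$$\langle y,v\rangle=\langle y,w\rangle=\langle y,z\rangle-t\langle y,e\rangle=d-\sum_i\frac{t}{t+\lambda_i(w)},$$
which tends to $-\infty$ as $t$ decreases to $-\lambda_d(w)$. This proves the claim.

It follows that $\iota w\in K\cap L$ and $\pi(\iota w)=x^H$. ∎

### 3.2 Recognition in low degree

Counting width is at most $n+1$, so Lemma 1 gives at best a linear bound on $d$. The next lemma shows that no superpolynomial bound holds for recognition. The construction extends the cubic polynomials used in [19].

**Lemma 2.** *Let $f$ be a $\mathrm{Sym}_n$-invariant polynomial on $\mathbb R^{[n]^2}$ of degree at most $d$, where $d\ge1$. Then $\{x\in\{0,1\}^{[n]^2}:f(x)\le0\}$ is recognized by a 2-manageable lift of degree $d$.*

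*Proof.* Use variables $(t,z,x)$, where $t$ and $z$ are scalars. Put
$$r=\Big(z^2+\sum_{i,j}(2x_{ij}-z)^2\Big)^{1/2},\qquad g=\epsilon z^df(x/z),$$
with $\epsilon>0$ so small that $|g|\le r^d$ everywhere. Let $h=r^dT_d(t/r)-g$. This is a homogeneous polynomial, because all exponents in $T_d$ have the parity of $d$.

For $r>0$, write $g/r^d=\cos\phi$ with $\phi\in[0,\pi]$. The roots of $h$ in $t$ are $r\cos((\phi+2\pi j)/d)$ for $0\le j<d$. For $r=0$ they are all zero. So $h$ is hyperbolic in direction $(1,0,0)$, and for $r>0$ its cone is given by $t\ge r\cos(\phi/d)$.

Let $L$ be defined by $z=1$ and $t=\sqrt{n^2+1}\cos(\pi/(2d))$. A Boolean $x$ has $r=\sqrt{n^2+1}$. Hence it is in the shadow exactly when $\phi\ge\pi/2$, that is, when $f(x)\le0$. ∎

## 4 From Lifts to Parity

We now drop all symmetry assumptions. For $0\le j\le k$, let $\kappa_j(k)=0$ if $j$ is odd, and
$$\kappa_j(k)=\prod_{i=1}^{j/2}\frac{-(2i-1)}{k-2i+1}\qquad\text{if $j$ is even.}$$
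Given $n$ and a degree $d$, put
$$\ell=2\big\lceil\log(8d^{3/2}n^{5/2})\big\rceil,\qquad\delta=\frac1{4n}.$$
For $a:\{\pm1\}^n\to V$ and $U\subseteq[n]$ with $|U|\ge\ell$, define
$$F_U=\sum_{S\subseteq U,\ |S|\le\ell}\kappa_{|S|}(|U|)\,\hat a(S).\tag{4}$$
When $|U|$ is even, this is the low-degree part of the average of $a$ over the points with $\sum_{i\in U}b_i=0$. When $|U|$ is odd there are no such points. We show that $F_U$ is nonetheless almost in the cone for some odd $U$. That is:

**Lemma 3.** *Let $K$ be a hyperbolicity cone of degree $d$, and suppose $\ell\le n^{2/9}/4$. For every $a:\{\pm1\}^n\to K$ there are a set $U$ of odd size greater than $\ell$, and a convex combination $a_*$ of the values of $a$, such that*
$$F_U+\delta\big(\mathbb Ea+a_*/n\big)\in K.$$

It suffices to prove this when all values of $a$ are interior to $K$. In the general case, add $\epsilon e_0$ to every value, for an interior point $e_0$, and let $\epsilon\to0$ along a sequence on which $U$ is constant and the coefficients of $a_*$ converge. The conclusion passes to the limit because $K$ is closed. So we assume from now on that the values are interior.

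### 4.1 Choosing a direction

The first step is to choose the direction of hyperbolicity so that no value of $a$ is very large.

**Lemma 4.** *There is a convex combination $a_*$ of the values of $a$ such that $a(b)\preceq d\,a_*$ for every $b$.*

*Proof.* Let $a_*$ maximize $h$ on the convex hull of the values, which is a compact subset of the interior of $K$. Take eigenvalues with respect to $a_*$. By (1), the derivative of $\ln h(a_*+t(a(b)-a_*))$ at $t=0$ is $\sum_i\lambda_i(a(b))-d$. By maximality, this is at most zero. The eigenvalues of $a(b)$ are non-negative, so each is at most $d$. ∎

Fix this $a_*$. For the rest of the section, eigenvalues and $\|\cdot\|$ are taken with respect to the interior point
$$e=\mathbb Ea+a_*/n.$$
Then $\mathbb Ea\preceq e$ and $0\preceq a(b)\preceq dn\,e$. Putting $\Lambda=d^{3/2}n$, we get
$$\sum_S\|\hat a(S)\|^2=\mathbb E\|a\|^2\le\Lambda^2.\tag{5}$$

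### 4.2 Locality without symmetry

The next lemma takes the place of the support theorem of [1].

**Lemma 5.** *There is a set $J\subseteq[n]$ of size $\lfloor n/2\rfloor$ with*
$$\sum_{S\subseteq J,\ |S|>\ell}\|\hat a(S)\|^2\le2^{-\ell}\Lambda^2.$$

*Proof.* Form $J$ by choosing one element of each pair $\{2i-1,2i\}\subseteq[n]$, uniformly and independently. Any given $S$ is contained in $J$ with probability at most $2^{-|S|}$. By (5), the expected value of the sum is at most $2^{-\ell}\Lambda^2$. ∎

Fix such a $J$. By the choice of $\ell$, the quantity $\eta=\sqrt n\,2^{-\ell/2}\Lambda$ satisfies $\eta\le\delta/2$.

### 4.3 Even sets

For even $U$, the vector $F_U$ is close to a true average of points of $K$. This bounds its eigenvalues from below. We also need to bound them from above.

**Lemma 6.** *If $U\subseteq J$ has even size $k\ge\ell$, then all eigenvalues of $F_U$ lie in $[-\delta/2,\,4\sqrt\ell]$.*

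*Proof.* Let $s(b)=\sum_{i\in U}b_i$ and $Z=\Pr[s=0]$. The standard estimate for the central binomial coefficient gives $1/Z\le\sqrt{2k}\le\sqrt n$. Let $\rho$ be the indicator of $s=0$ divided by $Z$, and put
$$G=\mathbb E[\rho a]\in K.$$

The coefficient $\hat\rho(S)=\mathbb E[\chi_S\mid s=0]$ vanishes unless $S\subseteq U$. In that case it depends only on $j=|S|$, and we call it $\mu_j$. For $1\le j\le k$ and $S\subseteq U$ of size $j-1$, the equation $\mathbb E[s\chi_S\mid s=0]=0$ reads
$$(j-1)\mu_{j-2}+(k-j+1)\mu_j=0,$$
where the first term is absent if $j=1$. Since $\mu_0=1$, it follows that $\mu_j=\kappa_j(k)$. Hence
$$G-F_U=\sum_{S\subseteq U,\ |S|>\ell}\hat\rho(S)\hat a(S).$$
We have $\sum_S\hat\rho(S)^2=1/Z\le n$. By the triangle inequality, Cauchy–Schwarz and Lemma 5,
$$\|G-F_U\|\le\eta.\tag{6}$$
By (2), this gives $F_U\succeq-\eta e$, which is the lower bound.

For the upper bound, note that $s$ takes only even values. So the indicator of $s=0$ equals $\frac2\pi\int_0^{\pi/2}\cos(\theta s)\,d\theta$. Writing $c_\theta=\cos(\theta s)$ and $A_\theta=\mathbb E[c_\theta a]$, we obtain
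$$G=\frac2{\pi Z}\int_0^{\pi/2}A_\theta\,d\theta.$$
For every $\theta$ we have $A_\theta\preceq\mathbb Ea\preceq e$, since $c_\theta\le1$.

Now put $\theta_0=\pi\sqrt{\ell/k}$ and suppose $\theta_0\le\theta\le\pi/2$. Then $k\sin^2\theta\ge4k\theta^2/\pi^2\ge4\ell$. The function $c_\theta$ is the real part of $\prod_{j\in U}(\cos\theta+\mathrm i\,b_j\sin\theta)$. So its Fourier coefficients are supported on subsets of $U$, and
$$|\hat c_\theta(S)|\le(\cos\theta)^{k-|S|}(\sin\theta)^{|S|}.$$
If $B$ is binomial with parameters $k$ and $\sin^2\theta$, then
$$\sum_{|S|\le\ell}\hat c_\theta(S)^2\le\Pr[B\le\ell]\le2^\ell\,\mathbb E\,2^{-B}=2^\ell\Big(1-\frac{\sin^2\theta}2\Big)^k\le2^\ell\exp(-2\ell)\le2^{-\ell}.$$

Split $A_\theta=\sum_{S\subseteq U}\hat c_\theta(S)\hat a(S)$ at degree $\ell$. By the last estimate and (5), the low part has norm at most $2^{-\ell/2}\Lambda$. By Lemma 5 and $\mathbb Ec_\theta^2\le1$, so does the high part. Thus $A_\theta\preceq2\cdot2^{-\ell/2}\Lambda\,e$ for these $\theta$. Integrating over the two ranges gives
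$$G\preceq\Big(\frac{2\theta_0}{\pi Z}+\frac{2\cdot2^{-\ell/2}\Lambda}Z\Big)e\preceq\big(2\sqrt{2\ell}+2\eta\big)e.$$
With (6), we conclude that $F_U\preceq(2\sqrt{2\ell}+3\eta)e\preceq4\sqrt\ell\,e$. ∎

### 4.4 A low-degree test

Membership in $K$ is governed by $h$, whose degree is too large for us. To separate the vectors of Lemma 6 from those well outside the cone, a polynomial of much smaller degree is enough.

**Lemma 7.** *There is a polynomial $\Phi$ on $V$ of degree at most $8\sqrt n\,\ell^{5/4}$ such that:*

1. *$\Phi(v)\le0$ if all eigenvalues of $v$ lie in $[-\delta/2,4\sqrt\ell]$;*
2. *$\Phi(v)>0$ if $v+\delta e\notin K$.*

*Proof.* Put $\gamma=\delta/(5\sqrt\ell)$ and $p=\lceil\ell/\sqrt{2\gamma}\rceil$. Then $p=\lceil\sqrt{10n}\,\ell^{5/4}\rceil\le4\sqrt n\,\ell^{5/4}$. Define
$$f(\lambda)=T_p\Big(1-\frac{2\lambda+\delta}{5\sqrt\ell}\Big)^2,\qquad\Phi(v)=\operatorname{tr}f(v)-d.$$
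By Section 2.1, $\Phi$ is a polynomial of degree at most $2p$.

For $\lambda\in[-\delta/2,4\sqrt\ell]$, the argument of $T_p$ is in $[-1,1]$. So $f(\lambda)\le1$, which gives the first item.

If $v+\delta e\notin K$, then some eigenvalue of $v$ is less than $-\delta$. At this eigenvalue the argument of $T_p$ exceeds $1+\gamma$. Since $1+x\ge2^x$ on $[0,1]$,
$$T_p(1+\gamma)\ge\tfrac12\big(1+\sqrt{2\gamma}\big)^p\ge2^{\ell-1}>d.$$
As $f$ is non-negative everywhere, the second item follows. ∎

### 4.5 The parity twist

*Proof of Lemma 3.* Let $D$ be the degree of $\Phi$. Since $\ell\le n^{2/9}/4$,
$$D\ell+\ell\le9\sqrt n\,\ell^{9/4}\le\frac{9n}{4^{9/4}}<\frac{2n}5\le|J|,\tag{7}$$
where the last inequality holds because $\ell\ge6$ forces $n$ to be large.

Partition $J$ into $J_0$ and $J_1$ with $|J_0|=\ell$. For $u\in\{0,1\}^{J_1}$, let
$$U(u)=J_0\cup\{i\in J_1:u_i=1\},\qquad k(u)=\ell+\sum_iu_i.$$
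Since $\ell$ is even, $|U(u)|=k(u)$ has the same parity as $\sum_iu_i$.

The vector $F_{U(u)}$ is a rational function of $u$, and we clear its denominators. Let
$$W(u)=\prod_{i=1}^{\ell/2}(k(u)-2i+1).$$
This is a polynomial of degree $\ell/2$ that is positive on $\{0,1\}^{J_1}$. By (4),
$$W(u)F_{U(u)}=\sum_{S\subseteq J,\ |S|\le\ell}W(u)\,\kappa_{|S|}(k(u))\Big(\prod_{i\in S\cap J_1}u_i\Big)\hat a(S).$$
For even $j\le\ell$, the product $W(u)\kappa_j(k(u))$ is a polynomial of degree $(\ell-j)/2$. So the right-hand side is a $V$-valued polynomial in $u$ of degree at most $\ell$.

Write $\Phi=\sum_{j\le D}\Phi_j$, with $\Phi_j$ homogeneous of degree $j$. Then
$$\Psi(u):=W(u)^D\,\Phi(F_{U(u)})=\sum_{j\le D}W(u)^{D-j}\,\Phi_j\big(W(u)F_{U(u)}\big)$$
is a polynomial of degree at most $D\ell$. By (7) this is less than $|J_1|$, so (3) applies to $\Psi$.

By Lemmas 6 and 7, $\Psi(u)\le0$ whenever $\sum_iu_i$ is even. By (3), the sum of $\Psi$ over the odd points equals its sum over the even points. Hence $\Psi(u)\le0$ for some odd $u$. For $U=U(u)$, the second item of Lemma 7 gives $F_U+\delta e\in K$. ∎

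## 5 Results and Applications

We first derive the main theorem, which applies to every set lying between the cut polytope and one particular relaxation of it. We then turn to specific polytopes, to certificates of non-negativity, and to recognition.

### 5.1 The main theorem

**Theorem 1.** *For all sufficiently large $n$ the following holds. Let $C$ be a set of symmetric $n\times n$ matrices such that:*

1. *$bb^{\mathrm T}\in C$ for every $b\in\{\pm1\}^n$;*
2. *$u^{\mathrm T}Xu\ge2/3$ for every $X\in C$ and every $u\in\{0,1\}^n$ of odd weight.*

*Then every hyperbolic lift of $C$ has degree greater than $2^{n^{2/9}/13}$.*

*Proof.* Suppose $C=\pi(K\cap L)$, where $K$ has degree $d\le2^{n^{2/9}/13}$. For large $n$,
$$\ell\le3\log d+5\log n+8\le n^{2/9}/4.$$
For each $b$, choose $a(b)\in K\cap L$ with $\pi(a(b))=bb^{\mathrm T}$. Let $U$ and $a_*$ be given by Lemma 3, let $k=|U|$, and let $u$ be the indicator vector of $U$.

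The affine function $\sigma(v)=u^{\mathrm T}\pi(v)u-2/3$ is non-negative on $K\cap L$. On the chosen points it takes the values
$$\sigma(a(b))=\Big(\sum_{i\in U}b_i\Big)^2-\frac23=k-\frac23+2\sum_{\{i,j\}\subseteq U}b_ib_j.$$
In particular, $\sigma(\mathbb Ea)\le n$ and $\sigma(a_*)\le n^2$.

By (4), $F_U$ is a linear combination of the points $a(b)$ whose coefficients sum to $\kappa_0(k)=1$. Therefore $F_U\in L$, and since $\kappa_2(k)=-1/(k-1)$,
$$\sigma(F_U)=k-\frac23+k(k-1)\kappa_2(k)=-\frac23.$$

Now consider
$$v=\frac{F_U+\delta\,\mathbb Ea+(\delta/n)\,a_*}{1+\delta+\delta/n}.$$
It is a convex combination of points of $L$, and it lies in $K$ by Lemma 3. But
$$(1+\delta+\delta/n)\,\sigma(v)\le-\frac23+\frac14+\frac14<0,$$
a contradiction. ∎

### 5.2 Lower bounds

**Polytopes.** The theorem applies at once to the cut polytope, and known reductions carry it further.

**Corollary 1.** *Every hyperbolic lift of $\mathrm{CUT}_n$ has degree $2^{\Omega(n^{2/9})}$. The same holds for every set that contains $\mathrm{CUT}_n$ and whose points are symmetric matrices within entrywise distance $1/(3n^2)$ of it. Every hyperbolic lift of $\mathrm{TSP}_n$ has degree $2^{\Omega(n^{1/9})}$, and so does every hyperbolic lift of the stable set polytope of a suitable $n$-vertex graph.*

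*Proof.* If $u$ has odd weight, then $u^{\mathrm T}b$ is odd. So $u^{\mathrm T}Xu\ge1$ on $\mathrm{CUT}_n$, and the stated perturbation changes this value by at most $1/3$. This gives the first two claims.

Fiorini et al. [5] show that $\mathrm{CUT}_m$ is an affine image of a face of $\mathrm{TSP}_n$ for some $n=O(m^2)$. They also show that it is an affine image of a face of the stable set polytope of a graph with $O(m^2)$ vertices. Both statements persist when $n$ is increased, by forcing additional cities into a fixed path or by adding isolated vertices. Taking $m=\Omega(\sqrt n)$ finishes the proof. ∎

**Certificates of non-negativity.** A program can also be used in the dual role, to certify valid inequalities, as in [19]. Since hyperbolicity cones need not be self-dual, this is a separate question. Let $\mathcal N_n$ be the cone of multilinear polynomials of degree at most two that are non-negative on $\{0,1\}^n$.

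**Corollary 2.** *Every hyperbolic lift of $\mathcal N_n$ has degree $2^{\Omega(n^{2/9})}$.*

*Proof.* Let $r=\lceil\log n\rceil$ and $m=n-r$. For a symmetric $m\times m$ matrix $X$, let $Q_X$ be the multilinear polynomial in $u_1,\dots,u_m,t_1,\dots,t_r$ that agrees on Boolean points with
$$u^{\mathrm T}Xu-1+\Big(\sum_{i=1}^mu_i-1-\sum_{j=1}^r2^jt_j\Big)^2.$$
The map $X\mapsto Q_X$ is affine and injective. So a lift of $\mathcal N_n$ gives a lift of $C=\{X:Q_X\in\mathcal N_n\}$ of the same degree.

Let $X=bb^{\mathrm T}$. At a Boolean point, either the last square is at least 1, or $u$ has odd weight and $u^{\mathrm T}Xu\ge1$. Hence $bb^{\mathrm T}\in C$.

For every $u$ of odd weight, some Boolean $t$ makes the last square vanish. So $u^{\mathrm T}Xu\ge1$ for all $X\in C$, and Theorem 1 applies. ∎

### 5.3 Recognition

Atserias, Dawar and Ochremiak prove that symmetric linear programs recognizing the Hamiltonian graphs have size $2^{\Omega(n)}$. For hyperbolic programs the situation is different.

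**Theorem 2.** *Every isomorphism-closed class of $n$-vertex graphs is recognized by a 2-manageable hyperbolic lift of degree $n^2$. For each fixed $k\ge2$, the least degree of a $k$-manageable lift that recognizes the Hamiltonian graphs is $\Theta(n)$.*

*Proof.* For the first claim, apply Lemma 2 to the multilinear polynomial that is 0 on the class and 1 on all other Boolean points. It is invariant because it is unique.

For Hamiltonicity, use $f=1-\sum_\tau\prod_ix_{i\tau(i)}$, where $\tau$ ranges over the $n$-cycles of $\mathrm{Sym}_n$. This polynomial has degree $n$. Adding the equations $x_{ij}=x_{ji}$ and $x_{ii}=0$ to $L$ restricts the class to undirected graphs. The lower bound follows from Lemma 1, since the Hamiltonian graphs have counting width $\Omega(n)$ [1, Section 5.2]. ∎

Thus hyperbolic programs recognize Hamiltonicity in linear degree, but need degree $2^{\Omega(n^{1/9})}$ to describe the travelling salesman polytope. This parallels the contrast found in [1] between recognizing graphs with a perfect matching and describing the matching polytope. Theorem 2 has no algorithmic consequence, as its polynomials may be hard to evaluate.

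## 6 Concluding Remarks

Theorem 1 shows that passing from semidefinite to hyperbolic programming does not yield small descriptions of the cut and travelling salesman polytopes, even if the defining polynomial is arbitrarily hard to compute. Three questions remain.

The first concerns the exponent. We do not obtain a bound of the form $2^{\Omega(n)}$. The value $2/9$ comes from (7), where a test of degree about $\sqrt n\,\ell^{5/4}$ is composed with a map of degree $\ell$.

The second concerns the matching polytope, for which exponential bounds are known for linear and semidefinite lifts [18, 13]. It has a natural parity twist, between its odd and even cuts. However, a random perfect matching avoids a balanced even cut only with exponentially small probability, and we have no analogue of the upper bound in Lemma 6.

The third concerns approximation. Corollary 1 tolerates only inverse-polynomial errors. It would be interesting to know whether hyperbolic relaxations of polynomial degree can improve on the constant factors that semidefinite relaxations achieve for constraint satisfaction problems.
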